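\documentclass[12pt]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\hdim}{\dim_{\mathrm H}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\osc}{osc}
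\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\graph}{graph}

\title[Weierstrass graphs in all real bases]{The Hausdorff dimension of Weierstrass graphs for all real bases and all phases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the graph of $\sum_{k\ge0} b^{-\alpha k}\cos(2\pi(b^kx+\theta_k))$ has Hausdorff dimension $2-\alpha$ for every real $b>1$, every $\alpha\in(0,1)$ and every choice of phases. This settles a conjecture of Mandelbrot, which was known for integer $b$ with zero phases, and for random phases. The result extends to vector-valued series of smooth periodic functions and, unless $1/b$ is an algebraic integer, of Lipschitz ones. The main tool is P.~Shmerkin's inverse theorem for $L^q$ norms of convolutions in $\R^d$.
\end{abstract}

\maketitle

\section{Introduction and main results}

We begin by fixing notation. Throughout, $b>1$ and $\alpha\in(0,1)$ are real numbers. We write $\T=\R/\Z$ and $e(x)=e^{2\pi ix}$, and regard functions on $\T$ as $1$-periodic functions on $\R$. Lebesgue measure is denoted by $\cL$, Hausdorff dimension by $\hdim$, and the oscillation of a real function $g$ on an interval $I$ by $\osc_I g$. Our first result is the following.

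\begin{theorem}\label{thm:W}
For all real $b>1$ and $\alpha\in(0,1)$, and every real sequence $(\theta_k)_{k\ge0}$, the graph of
\[
W(x)=\sum_{k=0}^\infty b^{-\alpha k}\cos\bigl(2\pi(b^kx+\theta_k)\bigr)
\]
has Hausdorff dimension $2-\alpha$.
\end{theorem}

It is a special case of a theorem on vector-valued series, in which the periodic function may change from one term to the next.

\begin{definition}
A family of functions $\T\to\R^d$ is \textbf{admissible} if it is uniformly bounded and uniformly Lipschitz. When $1/b$ is an algebraic integer, we also require that the functions be $C^\infty$, and that for each $r$ their $r$-th derivatives be uniformly bounded.
\end{definition}

The second requirement concerns only countably many bases, none of them rational.

\begin{theorem}\label{thm:main}
Let $(\varphi_k)_{k\ge0}$ be an admissible family of functions $\T\to\R^d$, and let
\begin{equation}\label{eq:f}
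f(x)=\sum_{k=0}^\infty b^{-\alpha k}\varphi_k(b^kx).
\end{equation}
Assume that there is $c>0$ such that
\begin{equation}\label{eq:osc}
\osc_I\langle v,f\rangle\ge c\,\cL(I)^\alpha
\end{equation}
for all unit vectors $v\in\R^d$ and all intervals $I\subset\R$ of length at most $1$. Then, for every Borel set $E\subset\R$ with $\cL(E)>0$,
\[
\hdim f(E)=\min\{d,1/\alpha\},\qquad \hdim\graph(f|_E)=\min\{1+d(1-\alpha),1/\alpha\}.
\]
\end{theorem}

The next remarks compare these statements with earlier work.

\begin{remark}
The value $2-\alpha$ was conjectured by Mandelbrot \cite{Mandelbrot}; see Berry and Lewis \cite{BerryLewis} for the version with phases. The corresponding formula for box dimension goes back to Kaplan, Mallet-Paret and Yorke \cite{KMY}. For real $b$, Mauldin and Williams \cite{MW} proved the lower bound $2-\alpha-O(1/\log b)$ for the Hausdorff dimension, and Przytycki and Urba\'nski \cite{PU} proved that it exceeds $1$. Hunt \cite{Hunt} obtained the value $2-\alpha$ almost surely, for independent uniform phases.

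For \emph{integer} $b$ and $\theta_k=0$, the conjecture was proved by Bara\'nski, B\'ar\'any and Romanowska \cite{BBR} in a range of $\alpha$, building on work of Ledrappier \cite{Ledrappier}, and then by Shen \cite{Shen} for all $\alpha$. These proofs view the graph as a repeller over the circle map $x\mapsto bx$. That description is lost when $b$ is not an integer or the phases are arbitrary, and to the best of our knowledge both cases were open.
\end{remark}

\begin{remark}
If all the $\varphi_k$ are equal, then \eqref{eq:osc} fails only when $\langle v,f\rangle$ is Lipschitz for some $v\ne0$. Theorem \ref{thm:main} therefore extends the dimension formulas of Ren and Shen \cite{RS21,RS24}, which require an integer base and a real analytic function; see \S\ref{subsec:RS}.
\end{remark}

We outline the proof for $d=1$. Let $\beta$ be the smallest entropy dimension of the distribution of values of a magnification of $f$. The task is to show that $\beta=1$. Magnifications which nearly attain $\beta$ can be found simultaneously for finitely many prescribed changes of phase, provided these lie in a certain compact group determined by $b$. We choose changes of phase that decay exponentially at high frequencies, so that any two of the resulting functions $F,F'$ differ by a function smoother than either. Locally, $F$ and $F'-F$ are then almost independent, and yet adding $F'-F$ to $F$ creates no entropy. If $\beta<1$, Shmerkin's inverse theorem \cite{Shmerkin} shows that $F'$ is essentially a function of $F$. This leads to a contradiction, because a linear combination of our functions is Lipschitz and non-constant.

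The independence only holds up to subexponential factors. This is why we need an inverse theorem for $L^q$ norms, which tolerates such losses, rather than Hochman's inverse theorem for entropy \cite{Hochman}.

Several ideas come from earlier work. Lower bounds for entropy obtained by summing over scales are the local entropy averages of Hochman and Shmerkin \cite{HS}. Our changes of phase play the role of the strong stable directions in \cite{Ledrappier}. Inverse theorems were applied to self-affine measures in \cite{BHR} and to Weierstrass functions in \cite{RS21}, and Orponen \cite{Orponen} combined the $L^q$ inverse theorem on the line with an approximate product structure to study projections. Corso and Shmerkin \cite{CS} used lower dimensional projections to rule out saturation, as we do when $d\ge2$.

\section{Rescaling lemmas}

Logarithms and Shannon entropies are in base $2$. We write $\cD_n$ for the partition of Euclidean space into half-open dyadic cubes of side $2^{-n}$, and $[y]_n$ for the cube containing $y$. The cubes that meet a set $A$ form the family $\cD_n(A)$, of cardinality $|A|_{2^{-n}}$. The random variable $U$ is uniform on $[0,1)$, and $n^*=\lceil n/\alpha\rceil$. Constants $C$ may change from line to line, and may depend on $b,\alpha,d$ and the admissible family.

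The entropy of $[Y]_n$, conditional or not, changes by $O(1)$ if $Y$ is moved by $O(2^{-n})$, subjected to an isometry, or dilated by a factor comparable to $1$. We use this without comment. We also use the inequality
\begin{equation}\label{eq:swap}
H(\xi\mid\eta)\ge H(\xi\mid\eta,\zeta)\ge H(\xi\mid\zeta)-H(\eta\mid\zeta).
\end{equation}

\subsection{Systems of series}

Let $\Phi\subset C(\T,\R^d)$ be admissible, compact, and invariant under translations of $\T$. By the Arzel\`a--Ascoli theorem, every admissible family lies in such a set. For $\omega=(\omega_k)\in\Phi^\Z$ put
\[
F_\omega(x)=\sum_{k\in\Z}b^{-\alpha k}\bigl(\omega_k(b^kx)-\omega_k(0)\bigr).
\]
The map $(\omega,x)\mapsto F_\omega(x)$ is continuous, and for all $x,y\in\R$,
\begin{equation}\label{eq:holder}
|F_\omega(x)-F_\omega(y)|\le C\sum_{k\in\Z}b^{-\alpha k}\min\{1,b^k|x-y|\}\le C|x-y|^\alpha .
\end{equation}
Let $(\sigma\omega)_k=\omega_{k+1}$. For $\kappa\in\T^\Z$, let $(\omega+\kappa)_k=\omega_k(\cdot+\kappa_k)$. Define
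\[
\gamma(x)=(b^kx\bmod1)_{k\in\Z},\qquad K=\overline{\gamma(\R)}\subset\T^\Z .
\]
Then $K$ is a compact group; we write $d\kappa$ for its Haar probability measure. Directly from the definitions,
\begin{equation}\label{eq:cocycle}
F_{\omega+\gamma(y)}(x)=F_\omega(x+y)-F_\omega(y),\qquad F_{\sigma\omega}(x)=b^\alpha F_\omega(x/b).
\end{equation}

\begin{definition}
A \textbf{system} in $\R^d$ is a non-empty compact set $\Omega\subset\Phi^\Z$, with $\Phi$ as above, such that $\sigma\Omega\subset\Omega$ and $\Omega+K=\Omega$. It is \textbf{non-degenerate} if, for all $\omega\in\Omega$ and $v\ne0$, the function $\langle v,F_\omega\rangle$ does not vanish identically on $\R$.
\end{definition}

Fix a system $\Omega$. Let $\cF$ be the family of functions
\[
F_{\omega,t}(x)=t^{-\alpha}F_\omega(tx),\qquad\omega\in\Omega,\quad t\in[1/b,1].
\]
For $J=[x,x+w)$ with $0<w\le1$, the magnification of $F$ on $J$ is
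\[
F^J(y)=w^{-\alpha}\bigl(F(x+wy)-F(x)\bigr).
\]
If $tw=b^{-k}t'$, with $k\ge0$ an integer and $t'\in[1/b,1]$, then \eqref{eq:cocycle} gives
\begin{equation}\label{eq:zoom}
(F_{\omega,t})^J=F_{\sigma^k\omega+\gamma(t'x/w),\,t'}.
\end{equation}
So $\cF$ is closed under magnification. By \eqref{eq:holder}, for $F\in\cF$ the interval $[x]_{n^*}$ determines $[F(x)]_n$ up to $C$ possibilities.

\subsection{Minimal entropy}

Set
\[
H_n(F)=H\bigl([F(U)]_n\bigr),\qquad h_n=h_n(\Omega)=\inf_{F\in\cF}H_n(F).
\]
Using \eqref{eq:swap} and magnifying the intervals of $\cD_{i^*}$, we get for $F\in\cF$ and $i,n\ge0$ that
\begin{equation}\label{eq:super}
H_{i+n}(F)-H_i(F)\ge H\bigl([F(U)]_{i+n}\mid[U]_{i^*}\bigr)-C\ge h_n-C.
\end{equation}
Hence $h_n-C$ is superadditive, and the limit
\[
\beta=\beta(\Omega)=\lim_{n\to\infty}h_n/n
\]
exists. By \eqref{eq:holder}, $\beta\le\min\{d,1/\alpha\}$. The first lemma says that the minimum is almost attained on average over a whole $K$-orbit.

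\begin{lemma}\label{lem:orbit}
For each $n\ge1$ there are $\omega\in\Omega$ and $t\in[1/b,1]$ such that
\[
\int_KH_n(F_{\omega+\kappa,t})\,d\kappa\le\beta n+C.
\]
\end{lemma}

\begin{proof}
Let $N$ be large, and choose $F\in\cF$ with $H_{2Nn}(F)\le h_{2Nn}+1$. Then
\[
H_{2Nn}(F)-H_{Nn}(F)\le h_{2Nn}-h_{Nn}+1\le N(\beta n+1),
\]
so $H_{i+n}(F)-H_i(F)\le\beta n+1$ for some $i\ge Nn$. Let $w=2^{-i/\alpha}$ and $u\in[0,w)$. Arguing as in \eqref{eq:super}, with the partition of $[0,1)$ at the points of $u+w\Z$, gives
\[
\sum_{x\in(u+w\Z)\cap[0,1-w]}w\,H_n\bigl(F^{[x,x+w)}\bigr)\le\beta n+C.
\]
Average over $u$ and use \eqref{eq:zoom}. We obtain $\omega^N\in\Omega$ and $t_N\in[1/b,1]$ with
\begin{equation}\label{eq:flow}
\int_0^{1-w}H_n\bigl(F_{\omega^N+\gamma(t_Nx/w),\,t_N}\bigr)\,dx\le\beta n+C.
\end{equation}

At the cost of $O(1)$, we may replace $H_n(F)$ by $\int_{[0,1]^d}H([F(U)+z]_n)\,dz$. This functional is continuous under uniform convergence on $[0,1]$, since for almost every $z$ the law of $F(U)+z$ gives no mass to the boundaries of the cubes. As $N\to\infty$ we have $w\to0$, so the law of $\gamma(t_NU/w)$ tends to Haar measure on $K$, as one checks on characters. The lemma follows by passing to the limit in \eqref{eq:flow} along a subsequence on which $(\omega^N,t_N)$ converges.
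\end{proof}

We also need lower bounds for projections, and for distributions other than that of $U$. For $1\le p\le d$, let $\Omega_p$ consist of the sequences $(P\omega_k)_k$, where $\omega\in\Omega$ and $P$ is a $p\times d$ matrix with orthonormal rows. This is a system in $\R^p$, and it is non-degenerate if $\Omega$ is. Put $\beta_p=\beta(\Omega_p)$ and $\beta_0=0$. Then $\beta_p\le\beta_d=\beta$. For a random variable $X$ in $[0,1)$, let
\[
\Delta_n(X)=n^*-H([X]_{n^*}).
\]
This quantity is non-negative and non-decreasing in $n$. It is at most $\log M$ if $X$ has a density bounded by $M$.

\begin{lemma}\label{lem:robust}
For each $\e>0$ there is $C_\e\ge1$ with the following property. Let $F\in\cF$, let $X$ be a random variable in $[0,1)$, and let $\zeta$ be a random variable with finitely many values. Let $\pi$ be an orthogonal projection of $\R^d$ which is a function of $\zeta$. Then, for all integers $i,n\ge0$,
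\begin{multline*}
H\bigl([\pi F(X)]_{i+n}\mid\zeta\bigr)\ge\bigl(\EE\beta_{\rank\pi}-\e\bigr)n\\
-C_\e\Bigl(\Delta_{i+n}(X)-\Delta_i(X)+H(\zeta\mid[X]_{i^*})+1\Bigr).
\end{multline*}
\end{lemma}

\begin{proof}
Suppose first that $i=0$ and $\zeta$ is constant. Let $p=\rank\pi$; we may assume $p\ge1$. Fix an integer $\ell\ge1$. For $j\ge0$ and $J\in\cD_{j^*}$ with $\PP(X\in J)>0$, consider the law of $[X]_{(j+\ell)^*}$ given $X\in J$. Let $D_J$ be its relative entropy with respect to the uniform distribution on the subintervals of $J$ of that generation. The mean of $D_J$ is $\Delta_{j+\ell}(X)-\Delta_j(X)$. We claim that
\begin{equation}\label{eq:window}
H\bigl([\pi F(X)]_{j+\ell}\mid X\in J\bigr)\ge h_\ell(\Omega_p)-C-C'_\ell D_J,
\end{equation}
with $C$ independent of $\ell$.

Indeed, at the cost of $O(1)$ we may replace $X$ by the left endpoint of $[X]_{(j+\ell)^*}$, which takes at most $2^{\ell^*}$ values in $J$. If $D_J$ is below a positive threshold depending on $\ell$, then Pinsker's inequality and the uniform continuity of entropy show that the left side is within $O(1)$ of its value for $X$ uniform on $J$. That value is at least $h_\ell(\Omega_p)-C$. If $D_J$ is above the threshold, the right side is negative for a suitable $C'_\ell$.

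By \eqref{eq:swap} and \eqref{eq:window}, if $\ell$ is large in terms of $\e$, then
\[
H\bigl([\pi F(X)]_{j+\ell}\mid[\pi F(X)]_j\bigr)\ge(\beta_p-\e)\ell-C'_\ell\bigl(\Delta_{j+\ell}(X)-\Delta_j(X)\bigr).
\]
Summing over the multiples $j$ of $\ell$ with $j+\ell\le n$ proves the special case.

In general, condition on both $\zeta$ and $J=[X]_{i^*}$; this can only decrease the left side. Let $\widetilde X$ be the image of $X$ under the increasing affine map from $J$ onto $[0,1)$, and apply the special case to $F^J$ and the conditional law of $\widetilde X$. Since $(i+n)^*\le i^*+n^*\le(i+n)^*+1$, the mean of $\Delta_n$ over these conditional laws is
\[
n^*-H\bigl([X]_{i^*+n^*}\mid[X]_{i^*},\zeta\bigr)\le\Delta_{i+n}(X)-\Delta_i(X)+H(\zeta\mid[X]_{i^*})+1.
\]
The lemma follows after increasing $C_\e$.
\end{proof}

\subsection{Changes of phase}

The arithmetic nature of $b$ enters only through the next lemma.

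\begin{lemma}\label{lem:phase}
Let $\omega\in\Omega$ satisfy $F_\omega\not\equiv0$. Then there are $\kappa\in K$, integers $r,M\ge1$, and $\alpha'\in(\alpha,1)$ such that, writing
\[
G_{\omega'}=\sum_{j=0}^r(-1)^{r-j}\binom rjF_{\omega'+j\kappa},
\]
the following hold:
\begin{enumerate}[\rm(a)]
\item For all $\omega'\in\Omega$, the function $F_{\omega'+\kappa}-F_{\omega'}$ is $\alpha'$-H\"older on $[0,1]$ with constant $M$.
\item For all $\omega'\in\Omega$, the function $G_{\omega'}$ is $M$-Lipschitz.
\item $G_{\omega+\kappa'}(x_0)\ne0$ for some $\kappa'\in K$ and $x_0\in[0,1/b]$.
\end{enumerate}
\end{lemma}

\begin{proof}
There is $x_0\in[0,1/b]$ for which $\psi(\kappa')=F_{\omega+\kappa'}(x_0)$ is not constant on $K$. Otherwise \eqref{eq:cocycle} would give $F_\omega(x+y)=F_\omega(x)+F_\omega(y)$ for all $x\in[0,1/b]$ and $y\in\R$. Then $F_\omega(Nx)=NF_\omega(x)$ for all positive integers $N$, so $F_\omega$ would vanish on $[0,1/b]$ by \eqref{eq:holder}, and hence on $\R$.

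Each character of $K$ has the form $\kappa\mapsto e(\sum m_k\kappa_k)$, with finitely many non-zero integers $m_k$, and is trivial exactly when $\sum m_kb^k=0$. Thus the dual of $K$ is the discrete group $\Z[b,1/b]$; let $\chi_\xi$ be the character corresponding to $\xi=\sum m_kb^k$. By duality, $K$ consists of the sequences in $\T^\Z$ that satisfy all the integer linear relations satisfied by $(b^k)$. As $\psi$ is continuous and not constant, $\widehat\psi(\chi_\xi)\ne0$ for some $\xi\ne0$. The corresponding Fourier coefficient of $\kappa'\mapsto G_{\omega+\kappa'}(x_0)$ is $(\chi_\xi(\kappa)-1)^r\widehat\psi(\chi_\xi)$. So (c) holds whenever $\chi_\xi(\kappa)\ne1$.

For (a) and (b), note that the terms with $k<0$ contribute uniformly Lipschitz functions, because $\sum_{k<0}b^{(1-\alpha)k}<\infty$. We choose $\kappa$ according to two cases.

\emph{Case 1: $1/b$ is not an algebraic integer.} There is a valuation $\operatorname{val}\colon\Q(b)^\times\to\Z$ which is non-negative on the integers and has $\operatorname{val}(b)>0$. For algebraic $b$, take a prime at which $1/b$ is not integral; for transcendental $b$, take the order of vanishing at $0$ of a rational function. The valuation is at least $j$ on $b^j\Z[b]$ for $j\ge0$, so $\xi\notin b^j\Z[b]$ for some $j$. By duality, some $\kappa\in K$ annihilates $b^j\Z[b]$ and has $\chi_\xi(\kappa)\ne1$. Then $\kappa_k=0$ for all $k\ge j$, and (b) holds with $r=1$.

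\emph{Case 2: $1/b$ is an algebraic integer.} The norm of $1/b$ is a non-zero integer, while $0<1/b<1$. Hence there is an embedding $\tau\colon\Q(b)\to\C$ with $\rho=|\tau(b)|<1$. For each $z\in\C$, the sequence $\kappa_k=\operatorname{Re}(z\tau(b)^k)\bmod1$ lies in $K$, and $\chi_\xi(\kappa)=e(\operatorname{Re}(z\tau(\xi)))$. Choose $z$ so that this is not $1$, and choose $r$ with $b^{1-\alpha}\rho^r<1$. For $k\ge0$, the $k$-th term of $G_{\omega'}$ involves an $r$-th difference of $\omega'_k$ with step $O(\rho^k)$. Its derivative is therefore
\[
O\bigl(b^{(1-\alpha)k}\rho^{rk}\|(\omega'_k)^{(r+1)}\|_\infty\bigr),
\]
and (b) follows from admissibility.

In both cases there is $\rho\in(0,1)$ such that $\kappa_k$ is within $O(\rho^k)$ of $0$ for $k\ge0$. Over a distance $w$, the $k$-th term of $F_{\omega'+\kappa}-F_{\omega'}$ thus varies by at most a constant times
\[
b^{-\alpha k}\min\{\rho^k,b^kw\}\le\bigl(b^{\alpha'-\alpha}\rho^{1-\alpha'}\bigr)^kw^{\alpha'}.
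\]
If $\alpha'>\alpha$ is close enough to $\alpha$, we can sum over $k\ge0$ to obtain (a).
\end{proof}

\section{Proofs of Theorems \ref{thm:W} and \ref{thm:main}}

\subsection{Shmerkin's inverse theorem}

For a finitely supported measure $\mu$, let $\|\mu\|_2^2=\sum_x\mu(x)^2$. We state the parts of \cite[Theorem 1.2]{Shmerkin} that we need, with $q=2$.

\begin{theorem}[Shmerkin]\label{thm:inverse}
Let $\delta>0$, and let $L\ge L_0(\delta,d)$ be an integer. There is $\e_0>0$ such that the following is true for all large $S$. Let $m=SL$, and let $\mu,\nu$ be probability measures on $2^{-m}\Z^d\cap[0,1)^d$ with $\|\mu*\nu\|_2\ge2^{-\e_0m}\|\mu\|_2$. Then there are sets $A\subset\supp\mu$ and $B\subset\supp\nu$, and integers $R_s\ge1$ and $k_s\in\{0,\dots,d\}$ for $0\le s<S$, such that:
\begin{enumerate}[\rm(i)]
\item $\|\mu|_A\|_2\ge2^{-\delta m}\|\mu\|_2$ and $\nu(B)\ge2^{-\delta m}$.
\item For each $I\in\cD_{sL}(A)$ we have $|A\cap I|_{2^{-(s+1)L}}=R_s$, and there is an orthogonal projection $\pi_I$ of rank $d-k_s$ with
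\[
R_s\ge2^{(k_s-\delta)L}\,|\pi_I(A\cap I)|_{2^{-(s+1)L}}.
\]
\item For each $I\in\cD_{sL}(B)$, the set $B\cap I$ is covered by the cubes of $\cD_{(s+1)L}$ that meet some affine $k_s$-plane $V_I$.
\end{enumerate}
\end{theorem}

In particular, $|A|=\prod_sR_s$ and $|B|\le C^S2^{L\sum_sk_s}$.

\subsection{Minimizers with a smoother difference}

The following proposition is the main step.

\begin{prop}\label{prop:key}
Let $\Omega$ be a system in $\R^d$ such that $\beta<d$, and $\beta_p=p$ for all $p<d$. Let $\alpha'>\alpha$. Suppose that, for $n$ in an infinite set of positive integers, $F_n,F'_n\in\cF$ satisfy
\[
H_n(F_n)\le\beta n+o(n),\qquad H_n(F'_n)\le\beta n+o(n),
\]
and that the functions $F'_n-F_n$ are $\alpha'$-H\"older on $[0,1]$ with a common constant. Then
\[
H\bigl([(F'_n-F_n)(U)]_n\mid[F_n(U)]_n\bigr)=o(n).
\]
\end{prop}

\begin{proof}
In this proof $C$ may also depend on the H\"older constant. Write $F=F_n$, $Y=F_n(U)$, $Y'=F'_n(U)$ and $Z=Y'-Y$. Suppose that the conclusion fails. After passing to a subsequence, there is $c\in(0,1)$ with
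\[
H([Z]_n\mid[Y]_n)\ge cn.
\]
Let $g=(d-\beta)c/(8d)>0$, and let $C_*$ be the constant of Lemma \ref{lem:robust} for $\e=g/8$. Fix $\delta>0$ with
\[
\delta\le c/32,\qquad(1+3C_*)\delta\le g/8.
\]
Then fix $L\ge L_0(\delta,d)$, large in terms of all the preceding constants. Asymptotic notation refers to $n\to\infty$ with these parameters fixed.

\medskip
\emph{Step 1: choice of scales.} By \eqref{eq:super}, $h_i\le H_i(F)\le H_n(F)-h_{n-i}+C$, and likewise for $F'_n$. So, uniformly for $0\le i\le n$,
\begin{equation}\label{eq:linear}
H([Y]_i)=\beta i+o(n),\qquad H([Y']_i)=\beta i+o(n).
\end{equation}
Let $\eta=c/(8d)$, and let $m=SL$ be the largest multiple of $L$ that does not exceed $\eta n\min\{1,\alpha'/\alpha-1\}$. Thus $m$ is comparable to $n$. The function $u(i)=H([Z]_i\mid[Y]_i)$ satisfies $u(i)\le di+C$ and
\[
u(i+j)-u(i)\le H\bigl([Z]_{i+j}\mid[Y]_i,[Z]_i\bigr)\le dj.
\]
Divide $[\lceil\eta n\rceil,n]$ into intervals of length $m$ and a shorter remainder. The range $[0,\lceil\eta n\rceil]$ and the remainder together contribute at most $cn/4+C$ to $u(n)$. Hence there is $i\in[\eta n,n-m]$ such that, with $Q=([Y]_i,[Z]_i)$,
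\begin{equation}\label{eq:Zlarge}
H([Z]_{i+m}\mid Q)\ge cm/2.
\end{equation}
Our choice of $m$ ensures that $i+m\le i\alpha'/\alpha$.

Taking integer and fractional parts coordinatewise, define
\[
y=2^{-m}\lfloor2^m\{2^iY\}\rfloor,\qquad z=2^{-m}\lfloor2^m\{2^iZ\}\rfloor .
\]
These take values in $2^{-m}\Z^d\cap[0,1)^d$. Given $Q$, they carry the same information as $[Y]_{i+m}$ and $[Z]_{i+m}$, respectively. Up to $C$ possibilities, $Q$ determines $[Y']_i$, and $(Q,[Y']_{i+m})$ determines $y+z$. Therefore \eqref{eq:linear} gives
\begin{equation}\label{eq:upper}
H(y\mid Q)\le\beta m+o(m),\qquad H(y+z\mid Q)\le\beta m+o(m).
\end{equation}
On an interval of $\cD_{i^*}$, the function $F'_n-F_n$ varies by at most $C2^{-i\alpha'/\alpha}\le C2^{-i-m}$. So $[U]_{i^*}$ determines $(Q,z)$ up to $C$ possibilities. By \eqref{eq:swap} and the second inequality in \eqref{eq:super},
\begin{equation}\label{eq:lower}
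H(y+z\mid Q,z)=H(y\mid Q,z)\ge h_m-C=\beta m-o(m).
\end{equation}

\medskip
\emph{Step 2: from entropy to $L^2$ norms.} For a discrete random variable $\xi$, let $\iota(\xi)$ be its information given $Q$, that is, minus the logarithm of the conditional probability of the value taken by $\xi$.

Fix $\e>0$. Suppose that the event $\{\iota(y)\le(\beta-2\e)m\}$ has probability $a>0$, and let $X$ be $U$ conditioned on it. For each value of $Q$, at most $2^{(\beta-2\e)m}$ values of $y$ occur on this event. Lemma \ref{lem:robust}, with $\zeta=Q$ and $\pi$ the identity, yields
\[
(\beta-2\e)m\ge(\beta-\e)m-C_\e\bigl(\log(1/a)+C\bigr).
\]
Thus $a\to0$. Since $\iota(y)\ge0$ and $\EE\iota(y)\le\beta m+o(m)$, we conclude that $\iota(y)/m\to\beta$ in probability.

Next let $\xi$ be either $y$ or $y+z$, so that $\iota(\xi,z)=\iota(y,z)$. The variable
\[
\Lambda=\iota(\xi)+\iota(z)-\iota(y,z)
\]
has mean $H(\xi\mid Q)-H(\xi\mid Q,z)=o(m)$, by \eqref{eq:upper} and \eqref{eq:lower}. Also $\EE2^{-\Lambda}\le1$, so the negative part of $\Lambda$ has bounded mean. Hence $\Lambda/m\to0$ in probability. Comparing the two choices of $\xi$ shows that $\iota(y+z)/m\to\beta$ in probability.

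Finally, $z$ takes at most $2^{dm}$ values, so $\PP(\iota(z)>dm+s)\le2^{-s}$ for $s\ge0$. With \eqref{eq:Zlarge}, this gives
\[
cm/2\le\EE\iota(z)\le cm/4+dm\,\PP\bigl(\iota(z)\ge cm/4\bigr)+2.
\]

Put $c_1=c/(12d)$. By the last three paragraphs, there is a sequence $\tau_n\to0$ such that, for large $n$, the event $\cE$ defined by
\begin{gather*}
|\iota(y)-\beta m|\le\tau_nm,\qquad|\iota(y+z)-\beta m|\le\tau_nm,\\
|\iota(y)+\iota(z)-\iota(y,z)|\le\tau_nm,\qquad\iota(z)\ge cm/4
\end{gather*}
has probability at least $2c_1$. Call a value of $Q$ \emph{good} if $\PP(\cE\mid Q)\ge c_1$. The good values have total probability at least $c_1$. All estimates below are uniform over them.

Fix a good $Q$, and let $\Gamma$ be the set of values of $(y,z)$ for which $\cE$ occurs. Let $\mu$ and $\nu$ be the laws of $y$ and $z$ given $Q$, restricted to the first and second projections of $\Gamma$ respectively, and normalized. The normalizing factors lie in $[1,1/c_1]$. So every atom of $\mu$ has mass $2^{-\beta m+o(m)}$, and every atom of $\nu$ has mass at most $c_1^{-1}2^{-cm/4}$. The set $\Sigma=\{y_0+z_0:(y_0,z_0)\in\Gamma\}$ has at most $2^{\beta m+o(m)}$ elements, and
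\[
(\mu*\nu)(\Sigma)\ge\sum_{(y_0,z_0)\in\Gamma}\PP(y=y_0\mid Q)\,\PP(z=z_0\mid Q)\ge c_12^{-\tau_nm}.
\]
By the Cauchy--Schwarz inequality,
\[
\|\mu*\nu\|_2^2\ge2^{-\beta m-o(m)}\ge2^{-o(m)}\|\mu\|_2^2.
\]

For large $n$, Theorem \ref{thm:inverse} now provides sets $A_Q,B_Q$ and integers $R_s(Q),k_s(Q)$. By (i) and the bounds on the atoms,
\begin{equation}\label{eq:Asize}
2^{(\beta-2\delta)m-o(m)}\le|A_Q|\le2^{\beta m+o(m)},
\end{equation}
and $|B_Q|\ge c_12^{(c/4-\delta)m}$. Since $L$ is large, the latter bound and (iii) give
\begin{equation}\label{eq:ks}
\sum_{s=0}^{S-1}k_s(Q)\ge cS/8.
\end{equation}

\medskip
\emph{Step 3: saturation makes $A_Q$ too large.} Regard $Q$ and $y$ as functions on $[0,1)$, and define a random point $X\in[0,1)$ as follows. Choose a good value of $Q$, with probability proportional to its original probability. Choose a value of $y$ uniformly from $A_Q$. Then choose $X$ uniformly from the set where $Q$ and $y$ take these values. From now on, expectations and entropies refer to $X$.

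By \eqref{eq:Asize} and the definition of $\cE$, the density of $X$ is at most $2^{2\delta m+o(m)}$. Hence, for large $n$,
\begin{equation}\label{eq:deficit}
\Delta_{i+m}(X)\le3\delta m.
\end{equation}

Let $i_s=i+sL$ and $\zeta_s=(Q,[F(X)]_{i_s})$. By \eqref{eq:holder}, $H(\zeta_s\mid[X]_{i_s^*})\le C$. For $0\le s<S$, the value of $\zeta_s$ specifies $Q$ and a cube $I\in\cD_{sL}(A_Q)$, and so it specifies the projection $\pi_s=\pi_I$ in (ii), of rank $d-k_s(Q)$. Given $\zeta_s$, the point $2^iF(X)$ lies within $\sqrt d\,2^{-m}$ of a fixed translate of $A_Q\cap I$. Thus $[\pi_sF(X)]_{i_{s+1}}$ takes at most $C|\pi_I(A_Q\cap I)|_{2^{-(s+1)L}}$ values. From (ii) and Lemma \ref{lem:robust} we get
\begin{align*}
\EE\log R_s&\ge(\EE k_s-\delta)L+H\bigl([\pi_sF(X)]_{i_{s+1}}\mid\zeta_s\bigr)-C\\
&\ge\bigl(\EE(k_s+\beta_{d-k_s})-\delta-g/8\bigr)L-C_*\bigl(\Delta_{i_{s+1}}(X)-\Delta_{i_s}(X)+C\bigr),
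\end{align*}
where $C$ does not depend on $L$.

By hypothesis, $k+\beta_{d-k}$ equals $\beta$ for $k=0$, and equals $d$ for $1\le k\le d$. In either case it is at least $\beta+(d-\beta)k/d$. Summing over $s$, and using \eqref{eq:ks} and \eqref{eq:deficit}, we find that
\[
\frac1m\EE\log|A_Q|\ge\beta+g-\frac g8-(1+3C_*)\delta-\frac{CC_*}{L}\ge\beta+\frac g2,
\]
since $L$ is large. This contradicts the upper bound in \eqref{eq:Asize}.
\end{proof}

\subsection{The value of the minimal entropy}

\begin{theorem}\label{thm:beta}
Every non-degenerate system in $\R^d$ has $\beta=\min\{d,1/\alpha\}$.
\end{theorem}

\begin{proof}
We use induction on $d$, so we may assume that $\beta_p=\min\{p,1/\alpha\}$ for $p<d$. For $d=1$ this only says that $\beta_0=0$. Suppose that $\beta<\min\{d,1/\alpha\}$. As $\beta_p\le\beta<1/\alpha$, we have $\beta_p=p$ for $p<d$, and Proposition \ref{prop:key} is available.

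For each $n$, let $(\omega^n,t_n)$ be given by Lemma \ref{lem:orbit}. Restrict $n$ to a subsequence along which $\omega^n\to\omega\in\Omega$, and apply Lemma \ref{lem:phase} to $\omega$. By part (c) and continuity, there are $c_0>0$ and a non-empty open set $O\subset K$ such that $|G_{\omega^n+\kappa'}(x_0)|\ge c_0$ for all $\kappa'\in O$ and all large $n$. The function
\[
\kappa'\longmapsto\sum_{j=0}^r\bigl(H_n(F_{\omega^n+\kappa'+j\kappa,\,t_n})-h_n\bigr)
\]
is non-negative, and its integral over $K$ is $o(n)$ by the invariance of Haar measure. Since $O$ has positive measure, the function is $o(n)$ at some point $\kappa'_n\in O$. Suppressing $n$ from the notation, put
\[
F^{(j)}=F_{\omega^n+\kappa'_n+j\kappa,\,t_n},\qquad G=\sum_{j=0}^r(-1)^{r-j}\binom rj\bigl(F^{(j)}-F^{(0)}\bigr).
\]
Then $H_n(F^{(j)})\le\beta n+o(n)$ for $0\le j\le r$. By Lemma \ref{lem:phase}(a), Proposition \ref{prop:key} applies to each pair $F^{(0)},F^{(j)}$. Therefore
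\begin{equation}\label{eq:determined}
H\bigl([G(U)]_n\mid[F^{(0)}(U)]_n\bigr)=o(n).
\end{equation}

We have $G(x)=t_n^{-\alpha}G_{\omega^n+\kappa'_n}(t_nx)$. So $G$ is $M$-Lipschitz, $G(0)=0$, and $|G(x_0/t_n)|\ge c_0$. Hence some coordinate $G_1$ of $G$ maps $[0,1)$ onto an interval of length at least $c_0/\sqrt d$. For each $I\in\cD_n$ meeting this interval, select one $J\in\cD_n$, $J\subset[0,1)$, with $G_1(J)\cap I\ne\emptyset$. Each $J$ is selected at most $M+2$ times. We can thus find a union $E$ of selected intervals with $c_2\le\cL(E)\le1/2$, where $c_2>0$ is independent of $n$. For $x\in E$, the interval $[G_1(x)]_n$ determines $[x]_n$ up to $2M+3$ possibilities.

Let $X$ be uniform on $E$, and let $Y=F^{(0)}(X)$. Conditioning on $U\in E$ multiplies the conditional entropy in \eqref{eq:determined} by at most $1/c_2$. It follows that
\[
H([X]_n\mid[Y]_n)=o(n).
\]
By Lemma \ref{lem:robust}, the entropy of $[F^{(0)}(U)]_n$ given $U\notin E$ is at least $\beta n-o(n)$. Since $H_n(F^{(0)})\le\beta n+o(n)$, concavity of entropy forces $H([Y]_n)\le\beta n+o(n)$. Consequently
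\[
H([X]_n,[Y]_n)\le\beta n+o(n).
\]
On the other hand, given $[X]_n$, the point $X$ is uniform on an interval of length $2^{-n}$. Magnifying this interval shows that
\[
H([X]_n,[Y]_n)\ge n+\log c_2+h_{\lfloor(1-\alpha)n\rfloor}-C=\bigl(1+(1-\alpha)\beta\bigr)n-o(n).
\]
The last two displays give $\alpha\beta\ge1$, contrary to our assumption.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

Given a series \eqref{eq:f} with $(\varphi_k)$ admissible, let $\omega^0_k=\varphi_k$ for $k\ge0$ and $\omega^0_k=0$ for $k<0$. Then $F_{\omega^0}=f-f(0)$, and
\[
\Omega_f=\overline{\{\sigma^k\omega^0+\gamma(x):k\ge0,\ x\in\R\}}
\]
is a system.

\begin{lemma}\label{lem:osc}
Condition \eqref{eq:osc} holds for some $c>0$ if and only if $\Omega_f$ is non-degenerate.
\end{lemma}

\begin{proof}
By \eqref{eq:cocycle},
\[
F_{\sigma^k\omega^0+\gamma(b^kx)}(y)=b^{\alpha k}\bigl(f(x+b^{-k}y)-f(x)\bigr).
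\]
So \eqref{eq:osc} implies that $\osc_{[0,1]}\langle v,F_\omega\rangle\ge c$ for all unit $v$ and a dense set of $\omega\in\Omega_f$, hence for all $\omega\in\Omega_f$.

Conversely, if $\Omega_f$ is non-degenerate, compactness gives $T\ge1$ such that $\sup_{[-T,T]}|\langle v,F_\omega\rangle|>1/T$ for all unit $v$ and all $\omega\in\Omega_f$. Then $\langle v,f\rangle$ oscillates by at least $b^{-\alpha k}/T$ on each interval of length $2Tb^{-k}$, $k\ge0$. This implies \eqref{eq:osc}.
\end{proof}

Now let $f$ and $E$ be as in Theorem \ref{thm:main}. The upper bounds for the two dimensions hold for every $\alpha$-H\"older function, by the usual coverings. For the lower bounds, we may translate the variable and assume that $\cL(E\cap[0,1))>0$. By Lemma \ref{lem:osc} and Theorem \ref{thm:beta}, the system $\Omega_f$ has $\beta=\min\{d,1/\alpha\}$.

Fix a small $\e>0$. Applying Lemma \ref{lem:robust} to the uniform distribution on a Borel set $B\subset[0,1)$, we see that for all $F\in\cF$ and $n\ge0$,
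\begin{equation}\label{eq:heavy}
|F(B)|_{2^{-n}}\le C2^{(\beta-2\e)n}\quad\Longrightarrow\quad\cL(B)\le C'2^{-\e n/C_\e}.
\end{equation}

Let $\lambda$ be the law of $(U,f(U))$. For $j\ge1$, put $n=\lfloor(1-\alpha)j\rfloor$ and
\[
B_j=\bigl\{x\in[0,1):\lambda\bigl([(x,f(x))]_j\bigr)>2^{-j-(\beta-2\e)n}\bigr\}.
\]
The column over an interval $J\in\cD_j$, $J\subset[0,1)$, has mass $2^{-j}$. Hence $|f(B_j\cap J)|_{2^{-j}}\le2^{(\beta-2\e)n}$. Apply \eqref{eq:heavy} to $f^J\in\cF$ and the rescaled copy of $B_j\cap J$, and sum over $J$. This gives $\cL(B_j)\le C'2^{-\e n/C_\e}$, which is summable in $j$. By the Borel--Cantelli lemma, and since $\e$ is arbitrary,
\[
\liminf_{j\to\infty}\frac{-\log\lambda([w]_j)}{j}\ge1+(1-\alpha)\beta=\min\{1+d(1-\alpha),1/\alpha\}
\]
for $\lambda$-almost every $w$. As $\graph(f|_E)$ has positive $\lambda$-measure, the mass distribution principle gives the required lower bound for its dimension.

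The image is handled in the same way. Apply \eqref{eq:heavy} to $F=f-f(0)$ and the set of $x$ for which $[f(x)]_n$ has mass greater than $2^{-(\beta-2\e)n}$ under the law of $f(U)$. This shows that $\hdim f(E)\ge\beta$, and completes the proof.\qed

\subsection{Proof of Theorem \ref{thm:W}}\label{subsec:W}

Identify $\R^2$ with $\C$, and consider
\begin{equation}\label{eq:complex}
f(x)=\sum_{k=0}^\infty a_kb^{-\alpha k}e(b^kx),\qquad0<\inf_k|a_k|\le\sup_k|a_k|<\infty .
\end{equation}
The functions $a_ke(\cdot)$ are admissible for every $b$. Each $\omega\in\Omega_f$ has the form $\omega_k=a'_ke(\cdot)$, with $(a'_k)$ bounded and $a'_0\ne0$. For $v\in\C\setminus\{0\}$ and $\kappa\in K$,
\[
\langle v,F_{\omega+\kappa}(1/2)\rangle=\sum_{k\in\Z}b^{-\alpha k}\operatorname{Re}\Bigl(\bar va'_k\bigl(e(b^k/2)-1\bigr)e(\kappa_k)\Bigr),
\]
and the series converges absolutely. The numbers $\pm b^k$ are distinct, so the characters $e(\pm\kappa_k)$ of $K$ are distinct. The Fourier coefficient at $e(\kappa_0)$ is therefore $-\bar va'_0\ne0$. If $\langle v,F_\omega\rangle$ vanished identically, then by \eqref{eq:cocycle} and continuity so would $\langle v,F_{\omega+\kappa}\rangle$ for every $\kappa\in K$. Hence $\Omega_f$ is non-degenerate, and $f$ satisfies \eqref{eq:osc} by Lemma \ref{lem:osc}.

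Taking $a_k=e(\theta_k)$ and $v=1$, we see that $W=\operatorname{Re}f$ satisfies \eqref{eq:osc}. Theorem \ref{thm:main} with $d=1$ now gives the result, because $2-\alpha<1/\alpha$.\qed

\section{Connections and applications}

\subsection{The dichotomy of Ren and Shen}\label{subsec:RS}

For an integer $b$ and a real analytic $\varphi\colon\T\to\R$, Ren and Shen \cite{RS21} proved that $\sum b^{-\alpha k}\varphi(b^kx)$ is either real analytic or has a graph of Hausdorff dimension $2-\alpha$. In \cite{RS24} they obtained the formula below for vector-valued $\varphi$, under the same two assumptions.

\begin{corollary}\label{cor:dichotomy}
Let $b>1$ be real, and let $\varphi\colon\T\to\R^d$ be Lipschitz. If $1/b$ is an algebraic integer, assume that $\varphi$ is $C^\infty$. Let $f(x)=\sum_{k\ge0}b^{-\alpha k}\varphi(b^kx)$, and let $V$ be the space of those $v\in\R^d$ for which $\langle v,f\rangle$ is Lipschitz on $\R$. Then
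\[
\hdim\graph(f)=\min\bigl\{1+(d-\dim V)(1-\alpha),\,1/\alpha\bigr\}.
\]
In particular, when $d=1$, either $f$ is Lipschitz or its graph has Hausdorff dimension $2-\alpha$.
\end{corollary}

\begin{proof}
The case $V=\R^d$ is clear. The graph of $f$ is bi-Lipschitz equivalent to the graph of its projection to $V^\perp$, so we may assume that $V=\{0\}$.

Every element of $\Omega_f$ can be written as $\omega+\kappa$, where $\kappa\in K$, $\omega_k=\varphi$ for $k\ge0$, and $\omega_k\in\{0,\varphi\}$ for $k<0$. Suppose that $\langle v,F_{\omega+\kappa}\rangle\equiv0$. As in \S\ref{subsec:W}, it follows that $\langle v,F_\omega\rangle\equiv0$. The terms with $k<0$ sum to a Lipschitz function, so $\langle v,f\rangle$ is Lipschitz and $v=0$. Thus $\Omega_f$ is non-degenerate, and we conclude by Lemma \ref{lem:osc} and Theorem \ref{thm:main}.
\end{proof}

For example, let $\varphi(x)$ be the distance from $x$ to $\Z$. For $b=2$ the corollary recovers the dimension of the graphs of Takagi functions, found by B\'ar\'any, Hochman and Rapaport \cite{BHR}. It applies equally to $b=3/2$ or $b=\pi$.

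\subsection{Lacunary curves in the plane}

We checked in \S\ref{subsec:W} that the series \eqref{eq:complex} satisfies \eqref{eq:osc}. The case $d=2$ of Theorem \ref{thm:main} therefore gives the following.

\begin{corollary}
For every real $b>1$ and $\alpha\in(0,1)$, the curve \eqref{eq:complex} has Hausdorff dimension $\min\{2,1/\alpha\}$, and its graph has Hausdorff dimension $\min\{3-2\alpha,1/\alpha\}$.
\end{corollary}

The two-sided Weierstrass--Mandelbrot series $\sum_{k\in\Z}b^{-\alpha k}e(\theta_k)(1-e(b^kx))$ of \cite{BerryLewis} differs from a series \eqref{eq:complex} by a Lipschitz function. Hence the graphs of its real and imaginary parts also have Hausdorff dimension $2-\alpha$, for every choice of phases.

\subsection{The role of the hypotheses}

Some regularity of the periodic functions is necessary. Przytycki and Urba\'nski \cite{PU} showed that, for $b=2$ and $\varphi$ the Rademacher step function, the graph has Hausdorff dimension less than $2-\alpha$ when $2^\alpha$ is a Pisot number.

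When $1/b$ is an algebraic integer, our proof uses bounds on only $r+1$ derivatives, where $r$ is the integer chosen in Case 2 of Lemma \ref{lem:phase}. We do not know whether Lipschitz regularity suffices for these bases. Finally, the proof shows that the law of $W(U)$ has dimension $1$, but it does not decide whether this law is absolutely continuous.

\begin{thebibliography}{99}

\bibitem{BBR} K.~Bara\'nski, B.~B\'ar\'any and J.~Romanowska, \emph{On the dimension of the graph of the classical Weierstrass function}, Adv. Math. \textbf{265} (2014), 32--59.

\bibitem{BHR} B.~B\'ar\'any, M.~Hochman and A.~Rapaport, \emph{Hausdorff dimension of planar self-affine sets and measures}, Invent. Math. \textbf{216} (2019), 601--659.

\bibitem{BerryLewis} M.~V.~Berry and Z.~V.~Lewis, \emph{On the Weierstrass--Mandelbrot fractal function}, Proc. Roy. Soc. London Ser. A \textbf{370} (1980), 459--484.

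\bibitem{CS} E.~Corso and P.~Shmerkin, \emph{Dynamical self-similarity, $L^q$-dimensions and Furstenberg slicing in $\R^d$}, arXiv preprint, 2024.

\bibitem{Hochman} M.~Hochman, \emph{On self-similar sets with overlaps and inverse theorems for entropy}, Ann. of Math. (2) \textbf{180} (2014), 773--822.

\bibitem{HS} M.~Hochman and P.~Shmerkin, \emph{Local entropy averages and projections of fractal measures}, Ann. of Math. (2) \textbf{175} (2012), 1001--1059.

\bibitem{Hunt} B.~R.~Hunt, \emph{The Hausdorff dimension of graphs of Weierstrass functions}, Proc. Amer. Math. Soc. \textbf{126} (1998), 791--800.

\bibitem{KMY} J.~L.~Kaplan, J.~Mallet-Paret and J.~A.~Yorke, \emph{The Lyapunov dimension of a nowhere differentiable attracting torus}, Ergodic Theory Dynam. Systems \textbf{4} (1984), 261--281.

\bibitem{Ledrappier} F.~Ledrappier, \emph{On the dimension of some graphs}, Symbolic dynamics and its applications, Contemp. Math. \textbf{135}, Amer. Math. Soc., 1992, 285--293.

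\bibitem{Mandelbrot} B.~B.~Mandelbrot, \emph{Fractals: form, chance, and dimension}, W.~H.~Freeman, 1977.

\bibitem{MW} R.~D.~Mauldin and S.~C.~Williams, \emph{On the Hausdorff dimension of some graphs}, Trans. Amer. Math. Soc. \textbf{298} (1986), 793--803.

\bibitem{Orponen} T.~Orponen, \emph{On the Assouad dimension of projections}, Proc. Lond. Math. Soc. (3) \textbf{122} (2021), 317--351.

\bibitem{PU} F.~Przytycki and M.~Urba\'nski, \emph{On the Hausdorff dimension of some fractal sets}, Studia Math. \textbf{93} (1989), 155--186.

\bibitem{RS21} H.~Ren and W.~Shen, \emph{A dichotomy for the Weierstrass-type functions}, Invent. Math. \textbf{226} (2021), 1057--1100.

\bibitem{RS24} H.~Ren and W.~Shen, \emph{The high-dimensional Weierstrass functions}, arXiv preprint, 2024.

\bibitem{Shen} W.~Shen, \emph{Hausdorff dimension of the graphs of the classical Weierstrass functions}, Math. Z. \textbf{289} (2018), 223--266.

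\bibitem{Shmerkin} P.~Shmerkin, \emph{Inverse theorems for discretized sums and $L^q$ norms of convolutions in $\R^d$}, arXiv preprint, 2023.

\end{thebibliography}

\end{document}
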